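\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}

\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[The Euler equations beyond blow-up]{The Euler equations beyond blow-up: existence for all data and non-uniqueness from smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

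\begin{document}

\begin{abstract}
We prove that the incompressible Euler equations on $\T^2$ and $\T^3$ have a global weak solution obeying the energy inequality for every finite-energy initial datum. Each datum determines a time before which this solution is unique and conserves energy. Immediately after that time there are infinitely many solutions, and they can be taken strictly dissipative. We then show that this time can be finite for smooth data. By embedding the amplifier interaction of the Obukhov shell model in the 3D Euler equations, we construct a smooth force that drives the fluid from rest to a singularity at which uniqueness is lost. We end by discussing what remains open for unforced and for viscous fluids.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about what becomes of an incompressible fluid after it forms a singularity. The motion is governed by
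\begin{equation}\label{euler}
\begin{aligned}
\partial_tu+\div(u\otimes u)+\nabla p&=\nu\Delta u+f,\\
\div u&=0,\qquad u(0)=u^0,
\end{aligned}
\end{equation}
on $\T^d=(\R/2\pi\mathbb Z)^d$ with $d\in\{2,3\}$. Throughout, the force $f$ is smooth on $[0,\infty)\times\T^d$ and has zero spatial mean; $f=0$ is allowed. For $\nu>0$, Leray~\cite{leray} showed that every finite-energy datum has a global weak solution satisfying the energy inequality, so a flow can always be continued through a singularity. We study the Euler case $\nu=0$ and ask two questions. Does such a continuation always exist? If the data and force are smooth, is it unique?

\subsection{Blow-up and continuation}

Tao~\cite{tao} proposed to look for singularities by finding them in a shell model and then embedding the model in \eqref{euler}. Palasek~\cite{palasek} found one in the Obukhov model with super-exponentially separated frequencies. His inviscid solutions lose every prescribed positive amount of regularity, and he asked whether the mechanism can be transferred to the PDE. See \cite{cdp} for later work on such models. For the PDE itself, the situation is as follows.

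\begin{description}[leftmargin=.75cm,labelsep=.3cm]
\item[Blow-up] C\'ordoba and Mart\'inez-Zoroa~\cite{cm} built Euler singularities from layers of increasing frequency, with a $C^{1,\frac12-}$ force. In 2026 this was achieved with a smooth force~\cite{ab} and with no force~\cite{oaiE,zheng,abc}. Blow-up for $\nu>0$ with a smooth force was obtained in~\cite{oaiNS}; see also~\cite{lr}. A computer-assisted unforced example has been announced by Alp\"oge and Buckmaster, as reported in~\cite{survey}. These theorems describe the flow up to its first singular time.

\item[Existence] Every $L^2$ datum has global measure-valued solutions~\cite{dm} and dissipative solutions in the sense of Lions~\cite{lions}, but these need not solve \eqref{euler} as distributions. Wiedemann~\cite{wiedemann} constructed distributional solutions for every datum, but their energy jumps upward at $t=0$. Solutions obeying the energy inequality were obtained for a dense set of data in~\cite{sw}. To our knowledge, their existence for arbitrary data has remained open.

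\item[Non-uniqueness] De Lellis and Sz\'ekelyhidi~\cite{ds09,ds10} showed that the energy inequality does not select a unique solution. Further examples start from vortex sheets~\cite{sz} or from data in $C^{\frac13-}$~\cite{drs}, or use a non-smooth force~\cite{vishik,cheskidov}. In all of these, the roughness is present in the data or the force. The same is true of the examples of anomalous dissipation in~\cite{bd,cheskidov}. If data and force are smooth, weak--strong uniqueness~\cite{lions,bds} rules out both phenomena until the classical solution breaks down.
\end{description}

We answer the first question positively for all data, and the second negatively for a suitable smooth force. We do not prove a new blow-up theorem for $\nu>0$.

\subsection{Statement of the main theorems}

Write $\ip\cdot\cdot$ and $\|\cdot\|$ for the inner product and norm of $L^2(\T^d)$, and $H$ for the divergence-free fields in $L^2$. Set $E_0=\frac12\|u^0\|^2$. For a weakly continuous $u:[0,\infty)\to H$, define the energy balance
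\[
\E_u(t)=\frac12\|u(t)\|^2-\int_0^t\ip fu\,d\tau .
\]

\begin{define}
A weakly continuous $u:[0,\infty)\to H$ is an \emph{admissible solution} if the following hold.
\begin{enumerate}[(a)]
\item For all $t\geq0$ and all smooth divergence-free $\varphi(x)$,
\[
\ip{u(t)}\varphi=\ip{u^0}\varphi+\int_0^t\big(\ip{u\otimes u}{\nabla\varphi}+\ip f\varphi\big)\,d\tau.
\]
\item For $s=0$ and for almost every $s>0$, we have $\E_u(t)\leq\E_u(s)$ for all $t\geq s$.
\end{enumerate}
It is \emph{strictly dissipative after $T$} if $\E_u$ agrees almost everywhere on $(T,\infty)$ with a strictly decreasing function.
\end{define}

This is the Leray--Hopf notion of solution with the viscous term removed.

\begin{thm}[Existence and a dichotomy]\label{thm:exist}
Let $d\in\{2,3\}$ and $u^0\in H$. Then an admissible solution exists. Moreover, there is a time $T_{\rm u}\in[0,\infty]$ with the following properties.
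\begin{enumerate}[(i)]
\item All admissible solutions coincide on $[0,T_{\rm u})$, and $\E_u=E_0$ there.
\item If $T_{\rm u}<\infty$, there are infinitely many admissible solutions that are strictly dissipative after $T_{\rm u}$, and any two of them differ on every interval $(T_{\rm u},T_{\rm u}+\delta)$.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:visc}
Let $u^\nu$ be Leray--Hopf solutions of \eqref{euler} with the same datum and force. For every $t<T_{\rm u}$, we show in \S\ref{sec:exist} that $u^\nu(t)\to u(t)$ strongly in $L^2$ and $\nu\int_0^t\|\nabla u^\nu\|^2\to0$. Thus any dissipation anomaly or loss of compactness in the inviscid limit forces non-uniqueness for the Euler equations.
\end{remark}

\begin{remark}\label{rem:shear}
Non-uniqueness can begin at once for unforced data that are far more regular than $C^{1/3}$. For each $\alpha<1$ and all large integers $\lambda$, the steady shear flow $\sum_j\lambda^{-\alpha j}\sin(\lambda^jx_1)e_2\in C^\alpha$ has $T_{\rm u}=0$. See \S\ref{sec:release}.
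\end{remark}

Our second result shows that alternative (ii) occurs when there is no roughness in the data or the force.

\begin{thm}[Non-uniqueness from smooth data]\label{thm:smooth}
Let $d=3$, $u^0=0$, and $\gamma\in(0,1)$. There is a force $f\in C_c^\infty((0,\infty)\times\T^3)$ such that:
\begin{enumerate}[(i)]
\item the Euler equations have a smooth solution $u$ on $[0,1)$, which stays bounded in $C^s$ for $s<\gamma$ and is unbounded in $C^s$ for $s>\gamma$;
\item $T_{\rm u}=1$. More precisely, there are infinitely many bounded admissible solutions that equal $u$ on $[0,1)$, are strictly dissipative after time $1$, and differ pairwise on every interval $(1,1+\delta)$.
\end{enumerate}
\end{thm}

\begin{remark}
Since $\gamma$ may be arbitrarily small, part (i) is a forced PDE counterpart of the inviscid theorem of~\cite{palasek}. Blow-up itself is known from the works cited above, and our construction follows the layer method of \cite{cm,ab}. We give a complete proof because we need the truncated cascades to exist past the singular time. The main new conclusion is (ii).
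\end{remark}

\begin{remark}
Admissibility refers to the total energy. We do not claim the local energy inequality, and we do not claim that the solutions after $T_{\rm u}$ are vanishing viscosity limits.
\end{remark}

\subsection{The mechanism}

Both theorems use subsolutions, in which $u\otimes u$ is replaced by a larger stress $M$. Call the amount by which a subsolution stays below the energy bound its \emph{slack}. Convex integration turns a continuous subsolution with positive slack into infinitely many solutions~\cite{ds10,sz,sw}.

\subsubsection{Existence}
The subsolutions with a given datum form a nonempty convex set. This fact also underlies the variational approaches in \cite{brenier,bfh}. As long as no member of the set can have slack, strict convexity of the energy forces the set to consist of a single exact solution. Once slack is possible, we average subsolutions whose slack appears earlier and earlier. The average has slack at all later times, and this slack pays for smoothing it.

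\subsubsection{Smooth data}
The singular flow is a sum of waves $w_j$ with frequency $N_j$ and amplitude $N_j^{-\gamma}$, each amplified by its predecessor. After the blow-up we remove the waves in the opposite order. Removing a fraction $\theta(t)$ of $w_j$ frees energy of size about $\theta N_j^{-2\gamma}$, and requires an auxiliary stress of size about $\theta'N_j^{-1-\gamma}$. Since $\gamma<1$, the fraction $\theta$ may grow very fast, so the tiny amount of energy freed from $w_{j+1}$ suffices to start the removal of $w_j$. Slack therefore descends from infinite frequency in finite time. A passage from high to low frequencies along a lacunary sequence also drives the non-uniqueness in~\cite{cp}.

\medskip
\textbf{Plan of the paper:} In \S\ref{sec:motivation} we identify the Obukhov amplifier in an exact family of Euler flows. In \S\ref{sec:proof} we prove the two theorems. In \S\ref{sec:prospects} we discuss the unforced and viscous problems.

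\section{Motivating the cascade}\label{sec:motivation}

In the Obukhov model, the amplitude $Y_j$ of the $j$th shell grows through the term $N_{j-1}Y_{j-1}Y_j$. The PDE counterpart is the growth of a plane wave on a linear background flow~\cite{cc}. We use a background shear, and steer the wave with a very slow rotation. In a frame rotating with angular velocity $\Omega(t)$, the equations read
\begin{equation}\label{rot}
\partial_tu+u\cdot\nabla u+2\Omega\times u+\nabla p=f,\qquad\div u=0.
\end{equation}

Let $\{\xi,n\}=\{e_1,e_2\}$. Consider the shear $\Lambda x=(\Gamma\cdot x)e_3$, where $\Gamma$ is horizontal and $\kappa=\Gamma\cdot\xi>0$. Add a wave $b(t)F(Nn\cdot x)$ with $b=b_1\xi+b_3e_3$. The wave does not interact with itself, and the shear does not change its phase. If $2\Omega=\omega(t)\,e_3\times\xi$, then $2\Omega\times b=\omega(b_3\xi-b_1e_3)$. Hence the wave obeys
\begin{equation}\label{ode}
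b_1'=-\omega b_3,\qquad b_3'=-(\kappa-\omega)b_1 .
\end{equation}
A rotation about an axis perpendicular to $n$ does not alter \eqref{ode}, because its Coriolis force on the wave is parallel to $n$ and is absorbed by the pressure.

Write $b=\varrho e$ with $e=\cos\vartheta\,e_3-\sin\vartheta\,\xi$. Then \eqref{ode} becomes
\begin{equation}\label{polar}
\varrho'=\kappa\sin\vartheta\cos\vartheta\,\varrho,\qquad\vartheta'=\omega-\kappa\sin^2\vartheta .
\end{equation}
When the shear comes from the previous wave, $\kappa\approx N_{j-1}Y_{j-1}$. The first equation is then the Obukhov amplifier, with a coupling constant that we can switch on and off. Given a compactly supported rate $0\leq\sigma(t)\leq\kappa/4$, set
\begin{equation}\label{steer}
\vartheta=\frac12\arcsin\frac{2\sigma}\kappa,\qquad
\omega=\vartheta'+\kappa\sin^2\vartheta,\qquad
\varrho(t)=\exp\Big(-\int_t^\infty\sigma\Big).
\end{equation}
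These solve \eqref{polar}. The wave grows by the factor $\exp\int\sigma$ and ends as a steady shear in the direction $e_3$, which can amplify the next wave. The rotation required has size $(|\sigma'|+\sigma^2)/\kappa$, which is small when $\kappa$ is large.

We also need a bound for all solutions of \eqref{ode}. The system has trace zero. In the orthonormal frame $(e,e^\perp)$ it therefore takes the triangular form
\[
z_1'=\sigma z_1+k(t)z_2,\qquad z_2'=-\sigma z_2,\qquad |k|\lesssim\kappa+|\omega|+|\vartheta'|.
\]
If $\kappa\geq1$ and $|\omega|+|\vartheta'|\lesssim\kappa$, its propagator $U$ satisfies
\begin{equation}\label{prop}
|U(t,t')|\lesssim\kappa\,\frac{\varrho(t)}{\varrho(t')}\qquad(0\leq t-t'\leq2).
\end{equation}

The other Obukhov term, by which a wave acts back on lower frequencies, will be small in every $C^k$. We absorb it in the force.

\section{Proof of the main theorems}\label{sec:proof}

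For a vector field $r$ of mean zero on $\T^d$, set
\[
\cR r=\nabla\Delta^{-1}r+(\nabla\Delta^{-1}r)^T-(\Delta^{-1}\div r)I .
\]
This matrix is symmetric, $\div\cR r=r$, and $\|\cR r\|\lesssim\|r\|_{H^{-1}}$. We write $|S|$ for the operator norm of a matrix $S$.

\subsection{Subsolutions}

\begin{define}
A \emph{subsolution} is a pair $(v,M)$ with the following properties. The field $v:[0,\inf\emptyset)=[0,\infty)\to H$ is weakly continuous. The stress $M(t)$ is a weak-$*$ measurable family of symmetric matrix-valued measures on $\T^d$, with locally bounded mass and $M\geq v\otimes v\,dx$. Finally,
\begin{equation}\label{sub}
\ip{v(t)}\varphi=\ip{u^0}\varphi+\int_0^t\big(\ip M{\nabla\varphi}+\ip f\varphi\big)\,d\tau
\end{equation}
for all smooth divergence-free $\varphi$. Its \emph{slack} is
\[
S(t)=E_0+\int_0^t\ip fv\,d\tau-\frac12\int_{\T^d}\tr M(t).
\]
It is \emph{admissible} if $S\geq0$ almost everywhere.
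\end{define}

We record four facts.
\begin{enumerate}[(S1),leftmargin=1.2cm]
\item An admissible subsolution has $\E_v(t)\leq E_0$ for every $t$, by weak lower semicontinuity. Hence $\|v(t)\|\leq\|u^0\|+\int_0^t\|f\|$, and the mass of $M$ is bounded in terms of $u^0$ and $f$.
\item Finite and countable convex combinations of admissible subsolutions are admissible, and the slack is affine. This follows from (S1) and Jensen's inequality.
\item Admissible subsolutions exist for every datum in $H$ and every starting time. Indeed, along a subsequence $\nu\to0$, Leray--Hopf solutions $u^\nu$ converge weakly in $L^2$, locally uniformly in time, to some $v$. Also $u^\nu\otimes u^\nu$ converges weak-$*$ to some $M\geq v\otimes v$. The energy inequality passes to the limit after integration against nonnegative functions of time.
\item If $u$ is an admissible solution, then $(u,u\otimes u)$ is an admissible subsolution.
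\end{enumerate}

From convex integration we need only the following lemma. It originates in \cite{ds09,ds10}. This form is \cite[Lemma 3.1]{dfm} with constant density.

\begin{lem}[Oscillatory lemma]\label{lem:osc}
Let $d\in\{2,3\}$ and let $U\subset\R^{1+d}$ be bounded and open. Let $h$ and $M$ be continuous on $U$, with $M$ symmetric, $h\otimes h<M$, and $\tr M\leq K$. Then there are $w_k,G_k\in C_c^\infty(U)$, with $G_k$ symmetric and traceless, such that
\[
\partial_tw_k+\div G_k=0,\qquad\div w_k=0,\qquad(h+w_k)\otimes(h+w_k)<M+G_k,
\]
$w_k\rightharpoonup0$ in $L^2(U)$, and
\[
\liminf_k\int_U|w_k|^2\geq c(K)\int_U(\tr M-|h|^2)^2,\qquad c(K)>0.
\]
\end{lem}

\begin{proposition}[From slack to solutions]\label{prop:realize}
Let $(v,M)$ be a subsolution and $T\geq0$. Assume that $M=v\otimes v$ and $\E_v=E_0$ on $(0,T)$. Assume that $(v,M)$ is continuous on $(T,\infty)\times\T^d$, with $S(t)\geq c(t)$ there for a positive nondecreasing function $c$.

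Then there are infinitely many admissible solutions that equal $v$ on $[0,T]$, are strictly dissipative after $T$, and differ pairwise on every interval $(T,T+\delta)$. They are bounded if $M$ and $S$ are bounded.
\end{proposition}

\begin{proof}
Put $\tilde c(t)=\int_T^te^{T-\tau}c(\tau)\,d\tau$ and $h(t)=\int_T^te^{T-\tau}\tilde c(\tau)\,d\tau$. Then $h\in C^1$, $h(T)=0$, and $h'>0$ and $0<h<c$ on $(T,\infty)$. By adding a positive continuous function of $t$ times $I$ to $M$, we may assume
\[
S=h,\qquad v\otimes v<M\qquad\text{for }t>T.
\]
This does not affect \eqref{sub}.

Fix a compact interval $J\subset(T,\infty)$ and let $U$ be the interior of $J\times[-\pi,\pi]^d$. Let $X_0$ be the set of divergence-free $w\in C_c^\infty(U)$ for which some symmetric traceless $G\in C_c^\infty(U)$ satisfies
\[
\partial_tw+\div G=0,\qquad(v+w)\otimes(v+w)<M+G .
\]
Note that $0\in X_0$. All such $w$ and $G$ are uniformly bounded. In particular the $w$ are uniformly Lipschitz with values in $H^{-1}$, so weak $L^2$ convergence in $X_0$ implies convergence in $C(J;H^{-1})$.

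Let $X$ be the closure of $X_0$ in $C(J;H^{-1})$. Each $w\in X$ vanishes at the endpoints of $J$. Passing to weak-$*$ limits, it has a bounded traceless $G$ with $\partial_tw+\div G=0$ and $(v+w)\otimes(v+w)\leq M+G$.

The functional $I(w)=\int_U|v+w|^2$ is lower semicontinuous on the complete metric space $X$, so its points of continuity are dense. Let $w$ be such a point, and let $w_k\in X_0$ converge to $w$. Then $I(w_k)\to I(w)$, so $w_k\to w$ strongly in $L^2(U)$. Applying Lemma~\ref{lem:osc} to $(v+w_k,M+G_k)$ gives $\tilde w_k\in X_0$ with $\tilde w_k\to w$ in $X$ and
\[
\liminf_kI(\tilde w_k)\geq I(w)+c'\int_U(\tr M-|v+w|^2)^2,\qquad c'>0 .
\]
Continuity at $w$ forces $|v+w|^2=\tr M$ almost everywhere. A nonnegative matrix of trace zero vanishes, so $(v+w)\otimes(v+w)=M+G$. By density, we may take $w$ as small as we like in $C(J;H^{-1})$.

Now divide $(T,\infty)$ into compact intervals $J_n$, $n\in\mathbb Z$, accumulating at $T$ and at $\infty$. On each $J_n$ choose $w$ as above, with
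\[
\|w(t)\|_{H^{-1}}\leq2^{-|n|},\qquad|\ip{f(t)}{w(t)}|\leq\tfrac12h'(t).
\]
Set $w=0$ on $[0,T]$ and $u=v+w$. Then $u$ is locally bounded in $L^2$ and weakly continuous, and it solves the Euler equations. For almost every $t>T$,
\[
\E_u(t)=e(t)\coloneqq E_0-h(t)-\int_T^t\ip fw\,d\tau .
\]
The function $e$ is strictly decreasing, and $\frac12h\leq E_0-e\leq\frac32h$. Extend it by $E_0$ on $[0,T]$. Lower semicontinuity gives $\E_u\leq e$ everywhere, so $u$ is admissible.

Replacing $h$ by $4^{-k}h$, $k\geq0$, gives solutions whose energy balances differ at almost every $t>T$. The last assertion follows from $|u|^2=\tr M$.
\end{proof}

\subsection{Existence and the dichotomy}\label{sec:exist}

\begin{lem}[Smoothing]\label{lem:smooth}
Let $(v,M)$ be an admissible subsolution. Suppose $S\geq c$ almost everywhere on $(T,\infty)$, where $0<c\leq1$ is nondecreasing. Then there is a subsolution that agrees with $(v,M)$ on $[0,T]$, is continuous on $(T,\infty)\times\T^d$, and has slack at least $c/2$ there.
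\end{lem}

\begin{proof}
Let $(\chi_n)_{n\in\mathbb Z}$ be a locally finite smooth partition of unity on $(T,\infty)$, with compact supports that tend to $T$ as $n\to-\infty$. Put $c_n=c(\min\supp\chi_n)$ and $W(t)=\int_0^t\ip fv$.

Let $(v_n,M_n,f_n)$ be the mollification of $(v,M,f)$ at scale $\epsilon_n$, using a nonnegative kernel that averages over times in $(t,t+\epsilon_n)$. Then $M_n\geq v_n\otimes v_n$, and $\partial_tv_n+\div M_n-f_n$ is a gradient. Since $c$ is nondecreasing,
\[
\frac12\int\tr M_n(t)\leq E_0-c(t)+\sup_{0\leq\tau\leq\epsilon_n}W(t+\tau).
\]
The field $v$ is strongly continuous with values in $H^{-1}$. So, given $\eta>0$, we can choose $\epsilon_n$ such that on $\supp\chi_n$ each of
\[
(1+|\chi_n'|)\|v_n-v\|_{H^{-1}},\qquad\|f_n-f\|,\qquad\sup_{0\leq\tau\leq\epsilon_n}|W(t+\tau)-W(t)|
\]
is at most $\eta2^{-|n|}c_n$. We also require $\int\chi_n|\ip f{v_n-v}|\,dt\leq\eta2^{-|n|}c_n$.

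Set $\bar v=\sum\chi_nv_n$. Since $\sum\chi_n'=0$, the field
\[
r=\sum_n\chi_n(f_n-f)+\sum_n\chi_n'(v_n-v)
\]
is smooth for $t>T$. It has mean zero, because $f$ has mean zero and the mean of $v$ is constant. Also $\|r(t)\|_{H^{-1}}\lesssim\eta c(t)$. Define
\[
\bar M=\sum_n\chi_nM_n-\cR r+|\cR r|\,I .
\]
Then $\bar M\geq\bar v\otimes\bar v$, and $\partial_t\bar v+\div\bar M-f$ is a gradient. Moreover $\bar v(t)\rightharpoonup v(T)$ as $t\downarrow T$, so we may glue $(\bar v,\bar M)$ to $(v,M)$ at time $T$.

Every $\chi_n$ whose support meets $(T,t]$ has $c_n\leq c(t)$. Therefore
\[
\Big|\int_T^t\ip f{\bar v-v}\Big|\leq3\eta c(t).
\]
The new slack is thus at least $(1-C\eta)c(t)$, with $C$ depending only on $d$. Take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Let $T_{\rm u}$ be the supremum of those $T\geq0$ such that every admissible subsolution satisfies $\E_v(t)=E_0$ for all $t<T$.

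Let $(v,M)$ be admissible. For almost every $t<T_{\rm u}$,
\[
0\leq S(t)=\frac12\|v(t)\|^2-\frac12\int\tr M(t)\leq0,
\]
so $M=v\otimes v$. If $(v',M')$ is also admissible, then so is the midpoint of the two. Hence for $t<T_{\rm u}$,
\[
E_0=\E_{(v+v')/2}(t)=E_0-\tfrac18\|v(t)-v'(t)\|^2 .
\]
So all admissible subsolutions coincide on $[0,T_{\rm u})$ with one exact solution. By (S4), this proves (i). If $T_{\rm u}=\infty$, then (S3) also gives existence.

Suppose $T_{\rm u}<\infty$. By the definition of $T_{\rm u}$ and (S1), for each $n\geq1$ there are an admissible subsolution $(v_n,M_n)$ and a time $t_n<T_{\rm u}+1/n$ with
\[
\E_{v_n}(t_n)=E_0-\delta_n,\qquad\delta_n>0.
\]
After time $t_n$, replace it by an admissible subsolution issuing from $v_n(t_n)$, as (S3) allows. The result is admissible and has slack at least $\delta_n$ almost everywhere after $t_n$. By (S2), the combination $\sum_n2^{-n}(v_n,M_n)$ is admissible, and its slack is at least
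\[
c(t)=\min\Big\{1,\sum_{n:\,t_n<t}2^{-n}\delta_n\Big\}.
\]
This function is nondecreasing, and it is positive for every $t>T_{\rm u}$. Lemma~\ref{lem:smooth} and Proposition~\ref{prop:realize} now give (ii), and with it existence.
\end{proof}

To justify Remark~\ref{rem:visc}, note that every subsequential limit of $u^\nu$ is an admissible subsolution, and so equals $u$ on $[0,T_{\rm u})$. For $t<T_{\rm u}$ the energy inequality gives
\[
\frac12\|u^\nu(t)\|^2+\nu\int_0^t\|\nabla u^\nu\|^2\leq E_0+\int_0^t\ip f{u^\nu}\longrightarrow\frac12\|u(t)\|^2 .
\]
Together with the weak convergence $u^\nu(t)\rightharpoonup u(t)$, this proves both claims.

\subsection{Releasing the energy of a cascade}\label{sec:release}

Let $\Theta=0$ on $(-\infty,0]$, $\Theta=1$ on $[1,\infty)$, and
\[
\Theta(x)=\frac{e^{-1/x}}{e^{-1/x}+e^{-1/(1-x)}}\qquad(0<x<1).
\]
We will use the bound
\begin{equation}\label{theta}
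0\leq\Theta'\lesssim(\Theta+\eta)\log^2(1/\eta)\qquad(0<\eta\leq e^{-2}).
\end{equation}
It is clear for $x\geq\frac12$. For $x\leq\frac12$ we have $\Theta'\leq2x^{-2}\Theta\lesssim x^{-2}e^{-1/x}$. Use the first of these inequalities if $x\geq1/\log(1/\eta)$. Otherwise use the second, together with the monotonicity of $x^{-2}e^{-1/x}$.

Given times $t_j\downarrow T$ with $t_{j_0}\leq T+1$, put
\[
J_j=[t_{j+1},t_j],\qquad\theta_j(t)=\Theta\big((t-t_{j+1})/|J_j|\big)\qquad(j\geq j_0).
\]

\begin{lem}[Release of energy]\label{lem:release}
There is a constant $c_0>0$ with the following property. For $j\geq j_0-1$, let $u^j$ be smooth Euler solutions on $[T,t_j]$, where $t_{j_0-1}=t_{j_0}$. Let their forces $f^j$ be uniformly bounded. Suppose that $w_j=u^j-u^{j-1}$ has mean zero, and that $\sup_{[T,t_j]}\|u^j-u_*\|\to0$ for some $u_*\in H$. Put $g_j=f^j-f^{j-1}$. Suppose there are numbers $d_j>0$ with $d_{j+1}\leq d_j/8$ such that on $J_j$, for $j\geq j_0$,
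\begin{equation}\label{hyp}
\begin{gathered}
D_j\coloneqq\tfrac12\|u^j\|^2-\tfrac12\|u^{j-1}\|^2\geq d_j,\qquad|\ip{g_j}{w_j}|\leq\tfrac12d_j,\\
\log^2(d_j/d_{j+1})\,\|\cR w_j\|_{L^1}\leq c_0|J_j|\,d_j .
\end{gathered}
\end{equation}
On $J_j$ define
\begin{gather*}
v=u^j-\theta_jw_j,\qquad f=f^j-\theta_jg_j,\\
M=(1-\theta_j)u^j\otimes u^j+\theta_ju^{j-1}\otimes u^{j-1}+\theta_j'\big(\cR w_j+|\cR w_j|I\big).
\end{gather*}
Then $(v,M)$ is continuous on $(T,t_{j_0}]\times\T^d$. It is a subsolution with force $f$ and datum $u_*$ at time $T$, and its slack is at least $d_{j+1}/4$ on $J_j$.
\end{lem}

\begin{proof}
The definitions match at the endpoints of the $J_j$. Write $\theta=\theta_j$. Since $v=(1-\theta)u^j+\theta u^{j-1}$, we have $M\geq v\otimes v$. Also
\[
\partial_tv=(1-\theta)\partial_tu^j+\theta\partial_tu^{j-1}-\theta'w_j,
\]
so $\partial_tv+\div M-f$ is a gradient. On $J_j$ let
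\[
B(t)=\frac12\|u_*\|^2+\int_T^t\ip fv-\frac{1-\theta}2\|u^j\|^2-\frac\theta2\|u^{j-1}\|^2 .
\]
Then $B$ is continuous and $B(T+)=0$. The energy identities for $u^j$ and $u^{j-1}$ give
\[
B'=\theta'D_j-\theta(1-\theta)\ip{g_j}{w_j}.
\]
Since $\theta$ is nondecreasing and $|J_j|\leq1$, it follows that $B(t)-B(t_{j+1})\geq\frac12\theta(t)d_j$. Summing over the earlier intervals,
\[
B(t)\geq\tfrac12\big(d_{j+1}+\theta(t)d_j\big)\qquad\text{on }J_j .
\]
The slack is at least $B-3\theta'\|\cR w_j\|_{L^1}$. By \eqref{theta} with $\eta=d_{j+1}/d_j$ and by \eqref{hyp}, the subtracted term is at most $Cc_0(d_{j+1}+\theta d_j)$. Choose $c_0=1/(4C)$.
\end{proof}

For Remark~\ref{rem:shear}, let $u^j$ be the partial sums of the series, which are steady unforced solutions, and let $t_j=2^{-j}$. Then $d_j=D_j$ is a constant multiple of $\lambda^{-2\alpha j}$, and $\|\cR w_j\|_{L^1}\lesssim\lambda^{-(1+\alpha)j}$. Thus \eqref{hyp} holds for large $j$ if $\lambda^{1-\alpha}>2$ and $\lambda^{2\alpha}\geq8$. Continue $v$ as a steady solution after $t_{j_0}$ and apply Proposition~\ref{prop:realize}.

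\subsection{The cascade}\label{sec:cascade}

We now work on $\R^3$ with the rotating equation \eqref{rot}. Fix $\gamma\in(0,1)$ and a large $N_0$. For $j\geq0$ set
\[
L_j=\log N_j,\quad L_{j+1}=L_j^2,\quad a_j=N_j^{-\gamma},\quad A_j=a_jN_j,\quad T_j=1-2^{-j-1}.
\]
The notation $N_j^{o(1)}$ stands for a quantity bounded by $C_\delta N_j^\delta$ for every $\delta>0$, with $C_\delta$ independent of $j$. Fixed powers of $N_{j-1}$, $L_{j+1}$, and $2^j$ are all $N_j^{o(1)}$.

Let $\xi_j=e_1$ for even $j$ and $\xi_j=e_2$ for odd $j$, and put
\[
\Gamma_j=\sum_{i\leq j}A_i\xi_i,\qquad\Lambda_jx=(\Gamma_j\cdot x)e_3,\qquad\kappa_j=\Gamma_{j-1}\cdot\xi_{j-1}\in[A_{j-1},2A_{j-1}].
\]
For $j\geq1$, let $\sigma_j\geq0$ be a rescaled copy of a fixed bump function, supported in the interior of the second half of $[T_{j-1},T_j]$, with $\int\sigma_j=L_j^2$. Each $C^k$ norm of $\sigma_j$ is $N_{j-1}^{o(1)}$, and $\sigma_j\leq\kappa_j/4$ if $N_0$ is large. Define $\vartheta_j,\omega_j,\varrho_j$ by \eqref{steer} with $(\sigma,\kappa)=(\sigma_j,\kappa_j)$, and set
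\[
\Omega_j=\tfrac12\omega_j\,e_3\times\xi_{j-1},\qquad\Omega=\sum_{j\geq1}\Omega_j .
\]
For every $k$,
\begin{equation}\label{omega}
\|\Omega_j\|_{C^k}\leq N_{j-1}^{-(1-\gamma)+o(1)} .
\end{equation}
Hence $\Omega$ is smooth on $\R$. It vanishes for $t\geq1$ and at each $T_j$.

Finally, let $\mu=\frac14\min\{\gamma,1-\gamma\}$ and $d_j=N_j^{-2\gamma-\mu}$. Fields supported in $B(0,3)$ are also regarded as fields on $\T^3$.

\begin{proposition}[The waves]\label{prop:waves}
For $j\geq1$ there are smooth $w_j,p_j$ on $[0,2]\times\R^3$, supported in $\{t\geq T_{j-1}\}\times B(0,N_{j-1}^{-1})$, with $\div w_j=0$ and
\begin{equation}\label{core}
w_j=A_j(\xi_j\cdot x)e_3\qquad\text{for }|x|\leq N_j^{-1},\ t\geq T_j .
\end{equation}
Moreover, let
\[
g_j=\partial_tw_j+\Lambda_{j-1}x\cdot\nabla w_j+\Lambda_{j-1}w_j+w_j\cdot\nabla w_j+2\Omega\times w_j+\nabla p_j .
\]
There are integers $m_j\to\infty$ such that, for all large $j$,
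\begin{equation}\label{size}
\|g_j\|_{C^k_{t,x}}\leq N_j^{-\gamma}\quad(k\leq\gamma m_j),\qquad
\|w_j(t)\|_{C^k}\leq N_j^{k-\gamma+1/m_j}\quad(k=0,1),
\end{equation}
and, for $t\in[1,2]$,
\begin{equation}\label{energy}
\begin{gathered}
\tfrac12\|w_j\|^2+\ip{\Lambda_{j-1}x}{w_j}\geq d_j,\qquad\|\cR w_j\|_{L^\infty}\leq N_j^{-1/2},\\
|\ip{g_j}{w_j}|+\|\cR w_j\|_{L^1}\leq d_jN_j^{-2\mu}.
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
Fix an integer $m\geq1$. Constants may depend on $m$ until the last step. Abbreviate
\[
N=N_j,\quad\epsilon=N^{-1},\quad a=a_j,\quad n=\xi_j,\quad\Lambda=\Lambda_{j-1},\quad\varrho=\varrho_j,\quad\widetilde\Omega=\Omega_j+\Omega_{j+1}.
\]

\smallskip\noindent\textit{Step 1: profiles.}
Since $\Lambda^2=0$, the label $y=x-t\Lambda x$ satisfies $(\partial_t+\Lambda x\cdot\nabla)y=0$. For $t\leq2$, each of $|x|$ and $|y|$ is at most $5N_{j-1}$ times the other. Put $r=N_{j-1}^{-3}$. For large $N_0$,
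\begin{equation}\label{balls}
B(0,N^{-1})\subset B(0,\tfrac15N_{j-1}^{-4})\subset\{|y|<r\},\qquad\{|y|\leq2r\}\subset B(0,N_{j-1}^{-1}).
\end{equation}
We call $\{|y|<r\}$ the \emph{core}.

A \emph{profile} is a smooth function of $(t,x,s)\in[T_{j-1},2]\times\R^3\times\T$ that has mean zero in $s$ and is supported in $\{|y|\leq2r\}$. Write $Z=\cO(\lambda)$ if each derivative of $Z$, including that of order zero, is bounded by $N^{o(1)}\lambda\varrho(t)$. Since $\varrho\leq1$, we have $\cO(\lambda)\cO(\lambda')=\cO(\lambda\lambda')$.

We will evaluate profiles at $s=Nn\cdot x$, under which the gradient becomes $D=\nabla+\epsilon^{-1}n\partial_s$. For a vector profile $Z\perp n$, let $\Phi=\partial_s^{-1}Z$ be its mean-zero primitive, and define
\begin{equation}\label{W}
W=Z+\epsilon\,\partial_n\Phi-\epsilon(\div\Phi)\,n=D\cdot\Psi,\qquad\Psi=\epsilon(\Phi\otimes n-n\otimes\Phi).
\end{equation}
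Since $\Psi$ is antisymmetric, $D\cdot W=0$. The operator
\[
W\cdot D=W\cdot\nabla-(\div\Phi)\partial_s
\]
contains no negative power of $\epsilon$. Neither does $\Lambda x\cdot D=\Lambda x\cdot\nabla$.

Let $P$ be a scalar profile, and let an overline denote the mean in $s$. Define
\begin{align*}
\mathcal F(Z,P)&=(\partial_t+\Lambda x\cdot\nabla)W+\Lambda W+2\widetilde\Omega\times W+(W\cdot D)W-\overline{(W\cdot D)W}+\epsilon DP,\\
\mathcal L(Z,P)&=(\partial_t+\Lambda x\cdot\nabla)Z+\Lambda Z+2\widetilde\Omega\times Z+n\,\partial_sP,
\end{align*}
and $\mathcal N=\mathcal F-\mathcal L$. Every term of $\mathcal N$ is either quadratic or carries a factor $\epsilon\leq a$. Consequently, if two pairs $(Z,P)$ are $\cO(a)$ and differ by $\cO(\lambda)$, then their images under $\mathcal N$ differ by $\cO(a\lambda)$.

For a vector profile $G=\cO(\lambda)$, we solve $\mathcal L(Z,P)=G$ with $Z=0$ at $t=T_{j-1}$. The rotation $\Omega_{j+1}$ is perpendicular to $n$, so it contributes only to the $n$-component of this equation. In the coordinates $(t,y,s)$, the other two components form the system \eqref{ode} with a source. Its coefficients do not depend on $(y,s)$. By \eqref{prop} and Duhamel's formula, $Z=\cO(\lambda)$; time derivatives are estimated from the equation. The $n$-component then determines $P=\cO(\lambda)$. Call this solution $\mathcal L^{-1}G$. It is a pair of profiles, and it vanishes on the core if $G$ does.

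\smallskip\noindent\textit{Step 2: the iteration.}
Fix an odd $F\in C^\infty(\T)$ with $F(s)=s$ for $|s|\leq1$. Fix $\phi\in C_c^\infty(B(0,2))$ with $\phi=1$ on $B(0,1)$. Set
\[
Z_0=a\varrho(t)\big(\cos\vartheta_j\,e_3-\sin\vartheta_j\,\xi_{j-1}\big)\phi(y/r)F(s),\qquad
P_0=-2\partial_s^{-1}\big(n\cdot\widetilde\Omega\times Z_0\big).
\]
By \eqref{polar}, $\mathcal L(Z_0,P_0)=0$, and $(Z_0,P_0)=\cO(a)$. On the core these profiles do not depend on $x$, so $\mathcal N(Z_0,P_0)=0$ there. Define
\[
(Z_{i+1},P_{i+1})=(Z_0,P_0)-\mathcal L^{-1}\mathcal N(Z_i,P_i).
\]
By induction, the pairs with indices $i$ and $i+1$ differ by $\cO(a^{i+2})$, and all pairs equal $(Z_0,P_0)$ on the core. Moreover,
\[
\mathcal F(Z_m,P_m)=\mathcal N(Z_m,P_m)-\mathcal N(Z_{m-1},P_{m-1})=\cO(a^{m+2}).
\]

Let $W,\Psi$ be given by \eqref{W} with $Z=Z_m$. Let $\zeta(t)$ vanish near $T_{j-1}$ and equal $1$ after the midpoint of $[T_{j-1},T_j]$, with $\|\zeta\|_{C^k}\lesssim_k2^{jk}$. Define
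\[
w_j=\zeta(t)W(t,x,Nn\cdot x),\qquad p_j=\epsilon\zeta(t)P_m(t,x,Nn\cdot x).
\]
For $t\geq T_j$ we have $\varrho=1$ and $\vartheta_j=0$. So $w_j=aF(Nn\cdot x)e_3$ on the core, and \eqref{core} follows from \eqref{balls}.

\smallskip\noindent\textit{Step 3: estimates.}
Before the midpoint of $[T_{j-1},T_j]$ we have $\varrho=e^{-L_j^2}=N^{-L_j}$. There every derivative of $g_j$ is smaller than any power of $N$. After the midpoint,
\[
g_j=\overline{(W\cdot D)W}+\mathcal F(Z_m,P_m)\big|_{s=Nn\cdot x}+2\sum_{i\geq j+2}\Omega_i\times w_j .
\]
The first term has no fast variable, so each of its $C^k$ norms is at most $a^2N^{o(1)}$. The second has $C^k$ norm at most $a^{m+2}N^{k+o(1)}$. By \eqref{omega}, the third is smaller than any power of $N$ in each $C^k$. Therefore
\begin{equation}\label{gw}
\|g_j\|_{C^k_{t,x}}\leq N^{-2\gamma+o(1)}\quad(k\leq\gamma m),\qquad\|w_j(t)\|_{C^k}\leq N^{k-\gamma+o(1)}.
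\end{equation}
In particular $|\ip{g_j}{w_j}|\leq N^{-3\gamma+o(1)}$.

Let $t\in[1,2]$. The core contains a ball of radius $\frac15N_{j-1}^{-4}\gg N^{-1}$, so
\[
\|w_j\|^2\gtrsim N^{-2\gamma}N_{j-1}^{-12}.
\]
Next, $w_j=\div\Psi_j$ with $\Psi_j=\Psi|_{s=Nn\cdot x}$, and
\[
\|\Psi_j\|_{L^\infty}\leq N^{-1-\gamma+o(1)},\qquad\|\Psi_j\|_{C^{1/2}}\leq N^{-\frac12-\gamma+o(1)}.
\]
The operator $\cR\div$ is bounded on $L^2$ and on $C^{1/2}$. Using this, and integrating by parts in the first term below, we obtain
\[
|\ip{\Lambda x}{w_j}|+\|\cR w_j\|_{L^1}\leq N^{-1-\gamma+o(1)},\qquad\|\cR w_j\|_{L^\infty}\leq N^{-\frac12-\gamma+o(1)}.
\]

We have $2\gamma+3\mu<\min\{3\gamma,1+\gamma\}$. Hence there is $j(m)$ such that, for all $j\geq j(m)$, the wave built with $m$ iterations satisfies \eqref{energy}, and satisfies \eqref{size} with $m_j=m$. Take $j(m)$ strictly increasing. Use $m_j=m$ for $j(m)\leq j<j(m+1)$, and $m_j=1$ for $j<j(1)$. These choices are independent of one another, since the construction of $w_j$ involves the other levels only through $\Lambda_{j-1}$ and $\Omega$.
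\end{proof}

\subsection{Non-uniqueness from smooth data}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $w_0$ be a smooth divergence-free field on $[0,2]\times\R^3$, supported in $B(0,2)$, that vanishes near $t=0$ and equals $\Lambda_0x$ on $B(0,1)$ for $t\geq T_0$. Put
\[
g_0=\partial_tw_0+w_0\cdot\nabla w_0+2\Omega\times w_0,\qquad u^j=\sum_{i\leq j}w_i,\qquad f^j=\sum_{i\leq j}g_i .
\]
By \eqref{core}, $u^{j-1}=\Lambda_{j-1}x$ on a set containing the support of $w_j$. So $u^j$ is a smooth solution of \eqref{rot} on $[0,2]$ with force $f^j$. By \eqref{size} and interpolation, $u^j$ converges to a limit $\tilde u$ in $C_tC^s_x$ for every $s<\gamma$. On $[0,T_j]$ we have $\tilde u=u^j$.

\smallskip\noindent\textit{The force.}
Let $t_j=1+2^{-j}$ and let $j_0\geq2$ be large. Define $\theta_j$ as in \S\ref{sec:release} for $j\geq j_0$, and let $\theta_j=0$ for $j<j_0$. Set
\[
\tilde f=\sum_{j\geq0}(1-\theta_j)g_j .
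\]
Since $\|\theta_j\|_{C^k}\lesssim_k2^{jk}$, \eqref{size} shows that this series converges in every $C^k([0,2]\times\R^3)$. We have $\tilde f=f^j$ on $[0,T_j]$ and $\tilde f=f^j-\theta_jg_j$ on $J_j$.

To leave the rotating frame, let $Q(t)$ be the rotations determined by $Q'z=Q(\Omega\times z)$ and $Q(1)=I$. Let $V(t,z)=\chi(|z|)\,\Omega(t)\times z$, where $\chi$ is smooth, equals $1$ on $[0,2]$, and is supported in $[0,3)$. For $t<1$ put
\[
u(t,x)=Q(t)(\tilde u+V)(t,Q(t)^Tx).
\]
Since $V=\Omega\times z$ on the support of $\tilde u$, a direct computation shows that $u$ solves the Euler equations with force
\[
f(t,x)=Q\big(\tilde f+\partial_tV+\Omega\times V+(V-\Omega\times z)\cdot\nabla V\big)\big|_{z=Q^Tx}.
\]
This formula defines a smooth force on all of $[0,2]$, vanishing near $t=0$. For $t\geq1$ we have $Q=I$, $V=0$, and $f=\tilde f$. All velocities, pressures, and forces are supported in $B(0,3)$, so we may regard them on $\T^3$. Integrating the equations shows that $f$ has mean zero.

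\smallskip\noindent\textit{Proof of (i).}
The solution $u$ is smooth on $[0,1)$ and bounded in $C^s$ for $s<\gamma$. At time $T_j$ we have $V=0$, and $\tilde u=\Lambda_jx$ on $B(0,N_j^{-1})$. Hence
\[
\|u(T_j)\|_{C^s}\gtrsim A_jN_j^{s-1}=N_j^{s-\gamma}\qquad(\gamma<s<1),
\]
which is unbounded.

\smallskip\noindent\textit{Proof of (ii).}
As $t\uparrow1$, $u(t)$ converges uniformly to $u_*=\tilde u(1)$. So the energy identity $\E_u=0$ holds on $[0,1]$. For $t\in[1,2]$ the $u^j$ are ordinary Euler solutions, and
\[
D_j=\tfrac12\|w_j\|^2+\ip{\Lambda_{j-1}x}{w_j}.
\]
We have $\log(d_j/d_{j+1})\leq3L_j^2$ and $|J_j|=2^{-j-1}$. So \eqref{energy} implies \eqref{hyp} if $j_0$ is large.

Lemma~\ref{lem:release} now continues $u$ to $[1,t_{j_0}]$ as a subsolution $(v,M)$ with force $f$. Its slack is at least $d_{j+1}/4$ on $J_j$. The stress $M$ is bounded, because $\theta_j'|\cR w_j|\lesssim2^jN_j^{-1/2}$.

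At time $t_{j_0}$ the subsolution joins the smooth solution $u^{j_0-1}$. Follow that solution until $t=\frac32$. Then multiply it and its pressure by a smooth function of time that equals $1$ near $t=\frac32$ and vanishes for $t\geq2$. For $t\geq\frac32$, redefine $f$ as the resulting Euler residual. Then $f\in C_c^\infty((0,\infty)\times\T^3)$, and the slack is a positive constant after $t_{j_0}$.

Proposition~\ref{prop:realize} with $T=1$ gives the solutions asserted in (ii), so $T_{\rm u}\leq1$. By weak--strong uniqueness \cite{lions,bds}, every admissible solution equals $u$ on $[0,1)$; the force cancels in the relative energy. Hence $T_{\rm u}=1$.
\end{proof}

\section{Prospects for the unforced and viscous problems}\label{sec:prospects}

The force in Theorem~\ref{thm:smooth} builds the first shear, seeds each wave, supplies the steering rotation, and absorbs the mean stress and the remainder of the expansion. It is not needed for the passage from a cascade to non-uniqueness, since Lemma~\ref{lem:release} applies equally when all $f^j$ vanish. An unforced singularity from smooth data will therefore lead to non-uniqueness whenever it has smooth approximations that survive long enough past the singular time to satisfy the hypotheses of that lemma. The constructions in \cite{oaiE,zheng,abc} are natural candidates. We have not verified the hypotheses for them. Blow-up alone may not be enough: by Theorem~\ref{thm:exist}, what matters is whether slack can appear after the singular time.

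For $\nu>0$, the corresponding question is whether Leray--Hopf solutions with smooth data and force can be non-unique. Our argument does not decide this. The oscillations supplied by Lemma~\ref{lem:osc} come with no control of the Dirichlet integral. In addition, our waves have decreasing amplitudes, and viscosity would damp them long before they could be amplified. A viscous analogue would need a cascade with growing amplitudes, as in the viscous Obukhov blow-up of~\cite{palasek}, followed by a release of energy through finitely many scales at each positive time.

\begin{thebibliography}{99}

\bibitem{ab} L.~Alp\"oge and T.~Buckmaster. Blowup for the Euler equations with smooth forcing. Manuscript, 2026.

\bibitem{abc} L.~Alp\"oge, T.~Buckmaster, and M.~P. Coiculescu. Finite-time singularity formation for the three-dimensional Euler equations. arXiv:2611.26772, 2026.

\bibitem{bfh} D.~Breit, E.~Feireisl, and M.~Hofmanov\'a. Solution semiflow to the isentropic Euler system. \emph{Arch. Ration. Mech. Anal.}, 235:167--194, 2020.

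\bibitem{brenier} Y.~Brenier. The initial value problem for the Euler equations of incompressible fluids viewed as a concave maximization problem. \emph{Comm. Math. Phys.}, 364:579--605, 2018.

\bibitem{bds} Y.~Brenier, C.~De~Lellis, and L.~Sz\'ekelyhidi, Jr. Weak-strong uniqueness for measure-valued solutions. \emph{Comm. Math. Phys.}, 305:351--361, 2011.

\bibitem{bd} E.~Bru\`e and C.~De~Lellis. Anomalous dissipation for the forced 3D Navier--Stokes equations. \emph{Comm. Math. Phys.}, 400:1507--1533, 2023.

\bibitem{cheskidov} A.~Cheskidov. Dissipation anomaly and anomalous dissipation in incompressible fluid flows. arXiv:2311.04182, 2023.

\bibitem{cdp} A.~Cheskidov, M.~Dai, and S.~Palasek. Cascade mechanisms for Navier--Stokes blow-up. arXiv:2609.26790, 2026.

\bibitem{cp} M.~P. Coiculescu and S.~Palasek. Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data. \emph{Invent. Math.}, 244:165--219, 2026.

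\bibitem{cm} D.~C\'ordoba and L.~Mart\'inez-Zoroa. Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force. arXiv:2309.08495, 2023.

\bibitem{cc} A.~D.~D. Craik and W.~O. Criminale. Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations. \emph{Proc. Roy. Soc. London A}, 406:13--26, 1986.

\bibitem{drs} S.~Daneri, E.~Runa, and L.~Sz\'ekelyhidi, Jr. Non-uniqueness for the Euler equations up to Onsager's critical exponent. \emph{Ann. PDE}, 7, 2021.

\bibitem{ds09} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr. The Euler equations as a differential inclusion. \emph{Ann. of Math.}, 170:1417--1436, 2009.

\bibitem{ds10} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 195:225--260, 2010.

\bibitem{dm} R.~J. DiPerna and A.~J. Majda. Oscillations and concentrations in weak solutions of the incompressible fluid equations. \emph{Comm. Math. Phys.}, 108:667--689, 1987.

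\bibitem{dfm} D.~Donatelli, E.~Feireisl, and P.~Marcati. Well/ill posedness for the Euler--Korteweg--Poisson system and related problems. \emph{Comm. Partial Differential Equations}, 40:1314--1335, 2015.

\bibitem{lr} Z.~Lei and X.~Ren. A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing. arXiv:2611.41379, 2026.

\bibitem{leray} J.~Leray. Sur le mouvement d'un liquide visqueux emplissant l'espace. \emph{Acta Math.}, 63:193--248, 1934.

\bibitem{lions} P.-L. Lions. \emph{Mathematical Topics in Fluid Mechanics, Vol.~1}. Oxford University Press, 1996.

\bibitem{oaiE} OpenAI. Finite time blowup for the Euler equation. Manuscript, 2026.

\bibitem{oaiNS} OpenAI. Finite time blowup for Navier--Stokes. Manuscript, 2026.

\bibitem{palasek} S.~Palasek. Finite-time blow-up in an elementary model of the 3D Navier--Stokes equations. arXiv:2605.13827, 2026.

\bibitem{survey} Recent AI constructions of Navier--Stokes singularities viewed in the light of classical vortex dynamics. arXiv:2612.09131, 2026.

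\bibitem{sz} L.~Sz\'ekelyhidi, Jr. Weak solutions to the incompressible Euler equations with vortex sheet initial data. \emph{C. R. Math. Acad. Sci. Paris}, 349:1063--1066, 2011.

\bibitem{sw} L.~Sz\'ekelyhidi, Jr. and E.~Wiedemann. Young measures generated by ideal incompressible fluid flows. \emph{Arch. Ration. Mech. Anal.}, 206:333--366, 2012.

\bibitem{tao} T.~Tao. Finite time blowup for an averaged three-dimensional Navier--Stokes equation. \emph{J. Amer. Math. Soc.}, 29:601--674, 2016.

\bibitem{vishik} M.~Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I. arXiv:1805.09426, 2018.

\bibitem{wiedemann} E.~Wiedemann. Existence of weak solutions for the incompressible Euler equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28:727--730, 2011.

\bibitem{zheng} F.~Zheng. Finite-time blowup of the Euler equation without forcing. arXiv:2610.02509, 2026.

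\end{thebibliography}

\end{document}
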